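# Continuity of the Hausdorff dimension of κ-badly approximable matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f(\kappa)$ be the Hausdorff dimension of the set of $m\times n$ matrices with Lagrange constant at least $\kappa$. Moreira proved that $f$ is continuous for $m=n=1$, and Simmons asked whether this persists in higher dimensions. We prove that it does for vectors in the plane and for linear forms in two variables, for every norm and every $\kappa$. For arbitrary $m,n$ we prove continuity wherever $f>mn-1$, in particular for all small $\kappa$. In these cases, if $m+n\ge3$, the matrices with Lagrange constant exactly $\kappa$ already have dimension $f(\kappa)$. The proof combines a multi-level Cantor construction, a bilinear Fourier estimate and an argument with units of cubic fields.

## 1. Introduction

In 1928 Jarník [Ja] showed that the badly approximable numbers, a Lebesgue null set, have full Hausdorff dimension. Schmidt [Sc] extended this to systems of linear forms. A finer picture appears when the systems are sorted by their approximation constant. Fix norms $|\cdot|$ on $\mathbb R^m$ and $\mathbb R^n$. The *Lagrange constant* of a real matrix $A\in M_{m,n}$ is
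$$\mathcal L(A)=\liminf_{q\in\mathbb Z^n,\ |q|\to\infty}\ \min_{p\in\mathbb Z^m}|Aq-p|^m|q|^n ,$$
and we consider the non-increasing function
$$f(\kappa)=\dim_H\{A:\mathcal L(A)\ge\kappa\},\qquad \kappa>0 .$$

The behaviour of $f$ at $0$ is well understood. After work of Kurzweil [Ku] and Hensley [He] in dimension one, and of Broderick and Kleinbock [BK] in general, Simmons [Si] proved that
$$f(\kappa)=mn-\theta\kappa+o(\kappa)\tag{1.1}$$
with an explicit $\theta>0$. Away from $0$, the central result is Moreira's theorem [Mo] that $f$ is continuous when $m=n=1$. Its proof rests on continued fractions. Simmons [Si, §1.3] records the higher-dimensional case as an open problem:

> Is $f$ continuous for general $m$, $n$ and general norms?

Recent progress concerns the values of $\mathcal L$. Kleinbock [Kl] showed that their closure is an interval in higher dimensions, and Cheung, Wang and Zhang [CWZ] showed that they contain a Hall ray when $(m,n)=(2,1)$. Neither statement excludes jumps of $f$. To our knowledge, continuity of $f$ on an interval where it is positive has not been established in any case with $m+n\ge3$.

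### 1.1. The dimension function and the level sets

We answer Simmons' question completely in the first two open cases.

**Theorem 1.1.** *Let $(m,n)=(2,1)$ or $(1,2)$. For every choice of norms, $f$ is continuous on $(0,\infty)$.*

In general we obtain the following.

**Theorem 1.2.** *For all $m,n$ and all norms, $f$ is continuous at every $\kappa$ with $f(\kappa)>mn-1$.*

By (1.1), this range contains an interval $(0,\kappa_0)$. Simmons works with a set lying between $\{\mathcal L>\kappa\}$ and $\{\mathcal L\ge\kappa\}$, which does not affect continuity.

We also determine the dimension of the level sets $\Sigma(\kappa)=\{A:\mathcal L(A)=\kappa\}$. These are sets of exact approximation order, a subject studied in [BM, BS, HLW], taken here at the critical order $|q|^{-n/m}$. For the one-dimensional analogue of the next theorem see [MV].

**Theorem 1.3.** *Suppose that $m+n=3$, or that $m+n>3$ and $f(\kappa)>mn-1$. Then $\dim_H\Sigma(\kappa)=f(\kappa)$.*

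**Remark 1.1.** We do not decide continuity when $m+n\ge4$ and $f(\kappa)\le mn-1$. The only missing input there is condition (T) below. For $m=n=1$ the proof recovers Moreira's theorem.

### 1.2. Ideas of the proof and reduction to an entropy problem

Put $d=m+n$, and let $\mathcal X$ be the space of unimodular lattices in $\mathbb R^d$. Set
$$g_t=\begin{pmatrix}2^{nt/d}I_m&0\\0&2^{-mt/d}I_n\end{pmatrix},\qquad u_X=\begin{pmatrix}I_m&X\\0&I_n\end{pmatrix},\qquad \bar u_Y=\begin{pmatrix}I_m&0\\Y&I_n\end{pmatrix}.$$
Then $g_tu_X=u_{2^tX}g_t$ and $g_t\bar u_Y=\bar u_{2^{-t}Y}g_t$. The group $Z$ of block diagonal matrices in $SL_d(\mathbb R)$ commutes with $g_t$. Write $P^-=\{\bar u_Yz\}$ and $P^+=\{u_Xz\}$, where $z\in Z$.

Let $\|(x,y)\|=\max(|x|,|y|)$ and $\delta(\Lambda)=\min_{0\ne v\in\Lambda}\|v\|^d$. We have $\inf_t\|g_t(x,y)\|^d=|x|^m|y|^n$, and Dani's correspondence [Da] reads
$$\mathcal L(A)=\liminf_{t\to\infty}\delta(g_tu_A\mathbb Z^d).\tag{1.2}$$
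By Mahler's criterion the invariant set
$$\Omega_\kappa=\{\Lambda:\delta(g_t\Lambda)\ge\kappa\text{ for all }t\in\mathbb R\}$$
is compact. Let $h(\kappa)$ be the topological entropy of $g_1$ on it, with $h(\kappa)=0$ if it is empty. Entropies and $\log$ are taken in base $2$.

Matrices carry the maximum norm of their entries. Let $P_1^\pm\subset P^\pm$ be defined by $|X|,|Y|,|z-I|,|z^{-1}-I|\le1$, and put
$$E^+(\Lambda)=\{X:P_1^-u_X\Lambda\cap\Omega_\kappa\ne\emptyset\},\qquad E^-(\Lambda)=\{Y:P_1^+\bar u_Y\Lambda\cap\Omega_\kappa\ne\emptyset\}.$$
Write $N(E,s)$ for the number of balls of radius $s$ needed to cover $E$, and $E(s)$ for the $s$-neighbourhood of $E$. Let $B_R$ denote any ball of radius $R$. The following condition says that hyperplanes do not carry the full entropy.

**(T)** *There are $C$ and $0<\gamma\le h(\kappa)$ such that $N(E^\pm(\Lambda)\cap B_1\cap\Pi(s),s)\le Cs^{-h(\kappa)+\gamma}$ for all lattices $\Lambda$, all affine hyperplanes $\Pi$ and all $0<s\le1$.*

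**Proposition 1.1.** *(i) For every $\kappa>0$, $\lim_{\kappa'\uparrow\kappa}f(\kappa')\le h(\kappa)$.*

*(ii) Condition (T) holds if $h(\kappa)>mn-1$. It also holds if $d=3$ and $h(\kappa)>0$.*

This reduces everything to a lower bound.

**Theorem 1.4.** *If (T) holds at $\kappa$, then $\lim_{\kappa'\downarrow\kappa}f(\kappa')\ge h(\kappa)$. If moreover $d\ge3$, then $\dim_H\Sigma(\kappa)\ge h(\kappa)$.*

Our Cantor construction resembles that of Cao, Li, Wang and Zhou [CLWZ], who measure the points approximated by an irrational rotation at an exactly prescribed rate. They work with annuli about resonant points and discard the troublesome ones by a volume count. Since no single scale suffices, they assemble each level of a Cantor set from many sub-levels, and then distribute mass on it. Our annuli are the sets $\{A:\kappa\le|Aq-p|^m|q|^n<\kappa+\varepsilon\}$. A count shows that typical orbits for a measure of maximal entropy avoid the very thin ones.

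The new obstacle is the group $Z$. Gluing orbit segments, as in Katok's construction of horseshoes [Ka], leaves an error in $Z$ which the flow never contracts. A long segment comes very close to $\{\delta<\kappa\}$ and cannot tolerate this error. We use the sub-levels to remove it. Each of them improves an error $r^{5/2}$ to $r^{11/4}$ in time $O(\log(1/r))$, by means of commutators of $u_X$ and $\bar u_Y$. That these commutators are dense enough follows from a bilinear estimate. We prove it by Dolgopyat's method [Do], in the form developed by Dyatlov and Jin [DJ] (see also [BLT]).

## 2. Proof of Proposition 1.1

Fix $\kappa$, and write $\Omega=\Omega_\kappa$ and $h=h(\kappa)$. Implied constants may depend on the norms, on $\kappa$ and on parameters already fixed. They never depend on lattices or on the scale.

Every $w$ near $I$ has two decompositions
$$w=\bar u_*\,z_+(w)\,u_{X(w)}=u_*\,z_-(w)\,\bar u_{Y(w)},\qquad z_\pm(w)\in Z,$$
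where $*$ stands for a matrix that we need not name. All factors depend smoothly on $w$. For $p$ in a compact subset of $P^-$, the map $X\mapsto X(u_Xp)$ is uniformly bi-Lipschitz near $0$ and fixes $0$. This and the symmetric fact give
$$|X(w'w^{-1})|\asymp|X(w')-X(w)|,\qquad |Y(w'w^{-1})|\asymp|Y(w')-Y(w)|.\tag{2.1}$$
We use freely that $|\delta(w\Lambda)-\delta(\Lambda)|\ll|w-I|$, and that $w\mapsto w\Lambda$ is injective near $I$, uniformly for $\Lambda$ in a compact set. For $t\ge0$ we have
$$2^t(E^+(\Lambda)-X)\subset E^+(g_tu_X\Lambda),\qquad 2^t(E^-(\Lambda)-Y)\subset E^-(g_{-t}\bar u_Y\Lambda).\tag{2.2}$$
Hence covering estimates in $B_1$, such as (T), rescale to smaller balls.

**Lemma 2.1.** *For $\varepsilon>0$ and $0<s\le R\le1$, we have $N(E^\pm(\Lambda)\cap B_R,s)\ll_\varepsilon(R/s)^{h+\varepsilon}$. This remains true if the sets $P_1^\pm$ are enlarged to compact sets of the same form.*

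*Proof.* By (2.2) we may take $R=1$. Divide $B_1\times P_1^-$ into boundedly many small pieces. Let $(X,p)$ and $(X',p')$ lie in one piece, with $pu_X\Lambda,\ p'u_{X'}\Lambda\in\Omega$. These lattices differ by the small element $v=p'u_{X'-X}p^{-1}$, and $|X(v)|\asymp|X-X'|$. Conjugation by $g_1$ doubles $X(v)$ and does not expand the other factors. So if $|X-X'|\ge2^{-T}$, the two orbits are a fixed distance apart at some integer time at most $T+O(1)$. The definition of topological entropy now gives the bound. For $E^-$, reverse time. ∎

*Proof of Proposition 1.1 (i).* Fix $\varepsilon>0$, a small $c>0$ and a large integer $T$. The compact sets $\Omega_{\kappa'}$ decrease to $\Omega$ as $\kappa'\uparrow\kappa$. Choose $\kappa'<\kappa$ so that every lattice of $\Omega_{\kappa'}$ lies in $\{w\Lambda:\Lambda\in\Omega,\ |w-I|<c2^{-T}\}$. If $\mathcal L(A)\ge\kappa'$, then by (1.2) the lattice $g_tu_A\mathbb Z^d$ lies in this open set for all $t\ge t_0(A)$.

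Consider the matrices with a given $t_0$. If one of them lies in a cube with side $2^{-t}\le2^{-t_0}$ and centre $A_0$, then $2^t(A-A_0)$ is within $2^{-T}$ of $E^+(g_tu_{A_0}\mathbb Z^d)$. By Lemma 2.1, they meet $O_\varepsilon(2^{(h+\varepsilon)T})$ subcubes of side $2^{-t-T}$. Iterating gives $f(\kappa')\le h+\varepsilon+O_\varepsilon(1/T)$. ∎

*Proof of Proposition 1.1 (ii).* The first assertion is clear, since $N(B_1\cap\Pi(s),s)\ll s^{1-mn}$.

Let $d=3$ and $h>0$. We use only that $\Omega$ is compact and invariant. Passing to dual lattices reverses time and exchanges $E^+$ with $E^-$. Interchanging the two blocks does the same and also exchanges $m$ with $n$. So it suffices to treat $E^+$ for $(m,n)=(2,1)$. Put
$$C_0=\lceil800/h\rceil,\qquad C_1=3C_0+33,\qquad M=2C_1+6 .$$
For a large integer $l$, let
$$R=l\lceil2M/h\rceil,\qquad\eta=\frac{hl}{12R},\qquad\varepsilon=\frac{h\eta}{100}.$$
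The numbers $\eta$ and $\varepsilon$ do not depend on $l$.

Suppose that (T) fails. Then for arbitrarily large $T$ there are a lattice $\Lambda=g\mathbb Z^3$, a line $\Pi=\{\phi=\text{const}\}$ with $\phi$ a unit functional, and a $2^{-T}$-separated set
$$\mathcal S\subset E^+(\Lambda)\cap B_1\cap\Pi(2^{-T}),\qquad\#\mathcal S\ge2^{(h-\varepsilon)T}.$$
Extend $\phi$ to $\mathbb R^3$ by $\phi(x,y)=\phi(x)$. The forward orbits of the lattices $u_X\Lambda$, $X\in\mathcal S$, stay in a fixed compact set.

A *node* of time $t\in l\mathbb Z_{\ge0}$ is a dyadic square $I$ of side $2^{-t}$ that meets $\mathcal S$. Its *children* are the nodes of time $t+l$ inside it. Choose $X_I\in\mathcal S\cap I$ and write
$$g_tu_{X_I}g=b_I\gamma_I,$$
with $\gamma_I\in SL_3(\mathbb Z)$ and $b_I$ in a fixed compact set. Put $\pi_I=\phi\circ b_I$, a row vector of norm $\asymp1$. We classify only nodes with $t\le T-3R$.

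- $I$ is *rich* if it contains at least $2^{(h-\eta)R}$ nodes of time $t+R$.
- $I$ is *resonant* if $|\pi_I(v)|\le2^{-C_1l}$ for some $v\in\mathbb Z^3$ with $0<|v|\le2^{5l}$.

**Step 1: rich nodes define few lines.** Let $I'\subset I$ be a node of time $t+R$, and put $X=2^t(X_{I'}-X_I)$ and $b=u_Xb_I$. The point $[b^{-1}e_3]\in\mathbb P^2$ is a bi-Lipschitz function of $X$. It lies within $O(2^{-R})$ of the projective line $\ker\pi_I$, because $|\phi(X)|\ll2^{t-T}$. It belongs to
$$\mathcal U=\{[b^{-1}e_3]:b\in\mathcal F,\ P_1^-b\mathbb Z^3\cap\Omega\neq\emptyset\},$$
where $\mathcal F$ is a fixed compact set.

The group $P^-$ fixes $[e_3]$. Writing locally $b=pu_Xb_0$ and applying Lemma 2.1, we find that $\mathcal U$ meets $O(2^{(h+\eta)R})$ cells of a grid of mesh $2^{-R}$. Each rich line accounts for $\gg2^{(h-\eta)R}$ of these cells. Two lines at distance at least $2^{-Ml}$ share $O(2^{Ml})$ of them.

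If there were $Q=\lceil2^{hl/4}\rceil$ rich lines at such mutual distances, they would account for at least
$$cQ2^{(h-\eta)R}-O(Q^22^{Ml})\gg2^{(h+2\eta)R}$$
cells, which is impossible. So the rich lines lie in fewer than $Q$ balls of radius $2^{-Ml}$.

**Step 2: resonant nodes are rare.** Fix $X\in\mathcal S$, and suppose that its nodes at times $t<t'\le t+C_0l$ are both resonant. We obtain primitive vectors $v,v'\in g_tu_X\Lambda$ with
$$\|v\|,\ \|g_{t'-t}v'\|\le2^{6l},\qquad|\phi(v)|,\ |\phi(v')|\ll2^{-C_1l}.$$
The cross product $v\times v'=(x^*,y^*)$ lies in the dual lattice, and
$$|x^*|\ll2^{(12+C_0)l},\qquad|y^*|\ll2^{(6+C_0-C_1)l}.$$
After a further time $s=3(13+C_0)l$ it becomes $(2^{-s/3}x^*,2^{2s/3}y^*)$, which has length $O(2^{-l})$. By compactness it must vanish, so $v'=\pm v$.

Then $\|g_{(t'-t)/2}v\|\le2^{6l-(t'-t)/6}$, which forces $t'-t\le37l$. Thus at most $38$ of any $C_0$ consecutive nodes of $X$ are resonant. For large $T$ their proportion is below $h/20$.

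**Step 3: a non-resonant node $I$ has at most $2^{hl/2}$ rich children.** For a child $I'$, put $\gamma=\gamma_{I'}\gamma_I^{-1}$ and $X=2^t(X_{I'}-X_I)$. Then $g_lu_Xb_I=b_{I'}\gamma$. Consequently $|\gamma^{\pm1}|\ll2^{2l/3}$, each $\gamma$ comes from $O(1)$ children, and
$$\pi_{I'}\gamma=2^{l/3}\big(\pi_I+O(2^{-3R})\big).$$
If the claim fails, Step 1 gives $\gg2^{hl/4}$ distinct matrices $\gamma_1,\gamma_2,\dots$ whose children have lines in the same ball. The matrices $a_i=\gamma_1^{-1}\gamma_i$ satisfy
$$|a_i|\le2^{2l},\qquad\pi_Ia_i=\lambda_i\pi_I+O(2^{(1-M)l}),\qquad|\lambda_i|\asymp1.$$

Non-resonance implies that $|\pi_Ia|>2^{-C_1l}$ for every nonzero integer matrix $a$ with $|a|\le2^{5l}$. Applied to $a_ia_j-a_ja_i$, this shows that the $a_i$ commute.

Suppose that $a_2$ has a rational eigenvalue $\epsilon$, necessarily $\pm1$. It has an integer eigenvector $v$ with $|v|\ll2^{4l}$. Then
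$$|\lambda_2-\epsilon|\,|\pi_I(v)|\ll2^{(5-M)l},$$
so $|\pi_I(a_2-\epsilon I)|\ll2^{-(C_1+1)l}$. Hence $a_2=\epsilon I$, which is impossible because $a_2\ne I$ and $\det a_2=1$.

Therefore $\mathbb Q[a_2]$ is a cubic field and equals its own commutant. All the $a_i$ are units of this field, with conjugates of size $O(2^{2l})$. The logarithmic embedding sends the units, with kernel $\pm1$, to a lattice of rank at most $2$. Its shortest vector is bounded below by an absolute constant, since only finitely many algebraic integers of degree at most $3$ have all conjugates bounded by $2$. So there are only $O(l^2)$ such units, a contradiction.

**Step 4: conclusion.** Put the uniform measure on $\mathcal S$, let $\mathcal D_t$ be the partition into nodes of time $t$, and average over $t$. As $T\to\infty$, the chain rule shows that the conditional entropies $H(\mathcal D_{t+l}|\mathcal D_t)$ and $H(\mathcal D_{t+R}|\mathcal D_t)$ have averages at least $(h-\varepsilon)l-o(1)$ and $(h-\varepsilon)R-o(1)$.

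By Lemma 2.1, a node of time $t$ contains at most $2^{(h+\varepsilon)R}$ nodes of time $t+R$. So the average probability that a node is not rich is at most $2\varepsilon/\eta+o(1)<h/20$. By Step 2, outside an event of average probability $h/10$, the node at time $t$ is non-resonant and the next one is rich. A node has at most $4^l$ children, so Step 3 gives
$$(h-\varepsilon)l-o(1)\le1+\frac{hl}2+\frac h{10}\cdot2l .$$
This is false for large $l$. ∎

## 3. Proof of Theorem 1.4

We assume (T) throughout Sections 3.1–3.4. Section 3.1 collects the tools. Section 3.2 selects a reference orbit and shows how to correct errors along it. We build the Cantor set in Section 3.3 and estimate its dimension in Section 3.4. Theorems 1.1–1.3 are deduced in Section 3.5.

### 3.1. Preliminaries

Two orbits in $\Omega$ that stay close for all time differ by a small element of $Z$. Hence $g_1|_\Omega$ is entropy-expansive, and it has an ergodic measure of entropy $h$ [Bo, Mi]. Cut $\Omega$ into finitely many small Borel pieces, and cut each piece into *plaques*, its intersections with local orbits of $\{u_X\}$. We use the standard relation between entropy and dimension.

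**Lemma 3.1** ([LY], [EL, §7]). *Let $\mu$ be an ergodic $g_1$-invariant probability measure on $\Omega$ of entropy $h$. For $\mu$-almost every $\Lambda$, the conditional measure on the plaque of $\Lambda$ gives mass at most $s^{h-o(1)}$ to $\{u_X\Lambda:|X|\le s\}$ as $s\to0$. The same holds with $\bar u_Y$ in place of $u_X$.*

The next lemma is the count that discards thin annuli.

**Lemma 3.2.** *For every closed convex set $\mathcal K$ with nonempty interior,*
$$N\big(E^\pm(\Lambda)\cap B_1\cap(\partial\mathcal K)(s),s\big)\ll s^{-h+\gamma/2}.$$

*Proof.* Fix a large $B$. Split $\partial\mathcal K$ into $O(B^{mn})$ pieces, so that every point of a piece has an outer unit normal within $1/B$ of one vector $\nu$. For $X,X'$ in this piece, the two supporting inequalities give $|\langle X-X',\nu\rangle|\ll|X-X'|/B$.

So in any ball of radius $R\ge Bs$, the $s$-neighbourhood of the piece lies within $O(R/B)$ of a hyperplane. By (T), its intersection with $E^\pm(\Lambda)$ is covered by $C'B^{h-\gamma}$ balls of radius $R/B$, with $C'$ independent of $B$. Choose $B$ with $B^{\gamma/2}\ge C'$ and iterate. ∎

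**Lemma 3.3.** *There is $\sigma>0$ with the following property. Let $\omega$ be a real bilinear form on $M_{m,n}\times M_{n,m}$ of norm $\lambda\ge1$. Let $\nu^\pm$ be probability measures carried by the parts of sets $E^\pm(\Lambda^\pm)$ in a fixed bounded region. Suppose that they give mass at most $\lambda^{-h+\gamma/200}$ to each cube of side $1/\lambda$. Then for all $|\varphi^\pm|\le1$,*
$$\Big|\iint e^{i\omega(X,Y)}\varphi^+(X)\varphi^-(Y)\,d\nu^+(X)\,d\nu^-(Y)\Big|\ll\lambda^{-\sigma}.$$

*Proof.* Fix a large integer $B$, and let $B^l\le\lambda<B^{l+1}$. Take nested partitions $\mathcal D_j^+$ of $M_{m,n}$ into cubes of side $B^{-j}$, and $\mathcal D^-_j$ of $M_{n,m}$ into cubes of side $B^j/\lambda$. We ignore cubes of mass zero and write $|I|$ for the side of $I$.

Call $I$ *flat* if more than half of its mass lies within $B^{-1/4}|I|$ of a hyperplane. For a point $X$ or $Y$, let $b$ be the number of flat cubes of levels $1,\dots,l$ that contain it.

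**Step 1: the set $\{b>l/3\}$ has mass $O(\lambda^{-\sigma})$.** In each flat cube choose such a slab, and mark the children that meet it. Put $\varepsilon=\gamma/200$. By Lemma 2.1 and (T), for large $B$ a cube has at most $B^{h+\varepsilon}$ children, of which at most $B^{h+\varepsilon-\gamma/4}$ are marked.

Let $b'$ count the marked cubes containing a point. The set $\{b'\ge l/12\}$ has mass
$$\ll2^lB^{(h+\varepsilon-\gamma/48)l}\lambda^{-h+\varepsilon},$$
which is exponentially small in $l$ if $B^\varepsilon\ge2$. In a flat cube, the marked children carry more than half of the mass. Hence $\int2^{-b'}(4/3)^b\,d\nu^\pm\le1$, and the set $\{b>l/3,\ b'<l/12\}$ has mass at most $(2\cdot(3/4)^4)^{l/12}$. This is also exponentially small. We may therefore assume that $\varphi^\pm$ vanish where $b>l/3$.

**Step 2: the gain at one scale.** Let $X_I$ be the centre of $I$, and let $\nu_I^+$ be the normalized restriction of $\nu^+$ to $I$. Put
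$$F_I(Y)=\int e^{i\omega(X-X_I,Y)}\varphi^+(X)\,d\nu^+_I(X),\qquad\|F\|_J=\max\Big(\sup_J|F|,\ \frac B4|J|\operatorname{Lip}_JF\Big).$$
Take $I\in\mathcal D_j^+$ and $J\in\mathcal D_j^-$, so that $\lambda|I||J|=1$. Let $I'$ and $J'$ be independent random children, chosen according to mass. Put $a_{I'}=\|F_{I'}\|_J$ and $a^2=\mathbb E\,a_{I'}^2$. We have
$$F_I=\mathbb E\,e^{i\omega(X_{I'}-X_I,\,\cdot\,)}F_{I'}.$$
Thus $\sup_J|F_I|\le a$ and $\frac B4|J'|\operatorname{Lip}_{J'}F_I\le(\frac14+\frac1B)a\le a/2$. In particular $\|F_I\|_{J'}\le a$. We claim that if neither $I$ nor $J$ is flat, then
$$\mathbb E\|F_I\|_{J'}^2\le(1-\epsilon)a^2,\qquad\epsilon=\frac1{100B^2}.\tag{3.1}$$

Suppose not. Let $Y_{J'}$ maximize $|F_I|$ on the closure of $J'$, and put
$$v_{I'J'}=e^{i\omega(X_{I'}-X_I,Y_{J'})}F_{I'}(Y_{J'}),\qquad V_{J'}=\mathbb E_{I'}v_{I'J'}=F_I(Y_{J'}).$$
The bound on the Lipschitz term gives $a^2-|V_{J'}|^2\le\frac43(a^2-\|F_I\|^2_{J'})$. So $\mathbb E(a^2-|V_{J'}|^2)\le2\epsilon a^2$. Since $|v_{I'J'}|\le a_{I'}$, each of
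$$|v_{I'J'}-V_{J'}|,\qquad a-|V_{J'}|,\qquad a_{I'}-|v_{I'J'}|$$
has mean square at most $2\epsilon a^2$.

Take independent points $X_1,X_2\in I$ and $Y_1,Y_2\in J$, chosen according to mass, with children $I_1,I_2,J_1,J_2$. With probability greater than $3/4$, all the quantities above are at most $a/B$ for these children. In that event $|F_{I_s}(Y_{J_1})-F_{I_s}(Y_{J_2})|=O(a/B)$. Computing $v_{I_sJ_1}\overline{v_{I_sJ_2}}$ in two ways gives
$$a^2e^{i\omega(X_{I_s}-X_I,\,Y_{J_1}-Y_{J_2})}=V_{J_1}\overline{V_{J_2}}+O(a^2/B),\qquad s=1,2,$$
with absolute constants. As $\lambda|I||J|=1$, it follows that $\omega(X_1-X_2,Y_1-Y_2)=O(1/B)$.

On the other hand, $I$ is not flat. So with probability at least $1/2$, the functional $\omega(X_1-X_2,\cdot)$ has norm greater than $\lambda B^{-1/4}|I|$. Since $J$ is not flat either, $|\omega(X_1-X_2,Y_1-Y_2)|>B^{-1/2}$ with probability at least $1/4$. For large $B$ this is a contradiction, and (3.1) follows.

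**Step 3: iteration.** Put $\theta_0=1-\epsilon$. For a cube $I$, let $b(I)$ count the flat cubes of levels $1,\dots,l$ that strictly contain it. Set
$$S_j=\sum_{I\in\mathcal D^+_{j+1}}\ \sum_{J\in\mathcal D^-_j}\nu^+(I)\,\nu^-(J)\,\theta_0^{\,b(J)-b(I)}\|F_I\|_J^2 .$$
Step 2 gives $S_{j-1}\le\theta_0S_j$ for $1\le j\le l$; when a cube is flat, the weight supplies the missing gain. Also $S_l\le\theta_0^{-l/3}$. By Cauchy–Schwarz, the square of the integral in the lemma is at most $\theta_0^{-l/3}S_0\le\theta_0^{l/3}$. ∎

### 3.2. Two basic propositions

**Proposition 3.1.** *There is an orbit $\Lambda_t=g_t\Lambda_0$ in $\Omega$ with the following properties.*

*(a) We have $\min_{0\le t\le T}\delta(\Lambda_t)\ge\kappa+2^{-o(T)}$. There are $c_0>0$ and an unbounded set $\mathcal T\subset\mathbb N$ along which $\Lambda_T\to\Lambda_0$, such that $\delta(\Lambda_{T-s})\ge\kappa+c_02^{-s/2}$ for all $T\in\mathcal T$ and $s\ge0$.*

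*(b) Fix $K$. For all large integers $L$, and all integers $t\ge0$, $S\ge1$ with $t+S\le KL$, there is a set $\mathcal S\subset\Omega$ with $\#\mathcal S\ge2^{hS-8d^2L}$ such that:*

- *each $\Lambda\in\mathcal S$ satisfies $\Lambda=w\Lambda_t$ and $g_S\Lambda=w'\Lambda_{t+S}$, with $|w-I|,|w'-I|\le2^{-3L}$;*
- *the matrices $X(w)$ are $2^{-S}$-separated;*
- *$\delta(g_s\Lambda)\ge\kappa+2^{-L/2}$ for $\Lambda\in\mathcal S$ and $0\le s\le S$.*

*(c) If $d\ge3$, then $\liminf_{s\to\infty}\delta(\Lambda_{-s})=\kappa$.*

*Proof.* Let $\mu$ be an ergodic measure of entropy $h$ on $\Omega$. If $d\ge3$ we first adjust it, using the higher rank in the spirit of [Kl]. The function
$$\kappa(z)=\min\{\delta(g_sz\Lambda):\Lambda\in\operatorname{supp}\mu,\ 0\le s\le1\}$$
is continuous on $Z$, and $\kappa(I)\ge\kappa$. It takes arbitrarily small values on the connected group $SL_m(\mathbb R)\times SL_n(\mathbb R)$, because this group can make $|x|^m|y|^n$ arbitrarily small for a given lattice vector $(x,y)$. Choose $z$ with $\kappa(z)=\kappa$ and replace $\mu$ by $z_*\mu$. By ergodicity, (c) then holds for almost every $\Lambda_0$.

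By Egorov's theorem, the bound of Lemma 3.1 is uniform on sets $G$ of measure arbitrarily close to $1$. If $E\subset G$ meets every plaque in a set covered by $Q$ balls of radius $s$, then
$$\mu(E)\ll Qs^{h-o(1)}.\tag{3.2}$$

**Discarding thin annuli.** Fix $\varepsilon>0$. For an integer $t$, let $E_t$ be the set of $\Lambda\in G$ with $\delta(g_s\Lambda)<\kappa+2^{-\varepsilon t}$ for some $s\in[t,t+1]$. By Lemma 2.1, a plaque is covered by $2^{(h+o(1))t}$ balls of radius $2^{-t}$ centred in $\Omega$. The map $g_t$ takes each ball to a set $\{u_X\Lambda':|X|\le1\}$ with $\Lambda'\in\Omega$.

If $u_X\Lambda'\in g_tE_t$, then one of $O(1)$ vectors $(x,y)\in\Lambda'$ satisfies
$$|y|\asymp1,\qquad\kappa\le|x+Xy|^m|y|^n<\kappa+2^{-\varepsilon t}.$$
So $X$ is within $O(2^{-\varepsilon t})$ of the boundary of the convex set $\{X:|x+Xy|^m|y|^n\le\kappa\}$. Lemma 3.2 and (3.2), with $s=2^{-(1+\varepsilon)t}$, give
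$$\mu(E_t)\le2^{-\gamma\varepsilon t/2+o(t)}.$$

Apply the Borel–Cantelli lemma, and repeat the argument with time reversed. By recurrence, almost no orbit meets $\{\delta=\kappa\}$. Thus for almost every $\Lambda$, the quantity $\min_{|s|\le T}\delta(g_s\Lambda)-\kappa$ is positive for all $T$ and is $2^{-o(T)}$. Shrink $G$, keeping $\mu(G)>0$, so that this lower bound is uniform on $G$. Poincaré recurrence to $G$ now gives (a) for almost every $\Lambda_0\in G$.

**Proof of (b).** For large $L$, partition $\Omega$ into at most $2^{3d^2L}$ sets, in each of which any two lattices differ by some $w$ with $|w-I|\le2^{-3L}$. Let $E$ be the set of $\Lambda\in G$ that lie in the same parts as $\Lambda_0$ at times $t$ and $t+S$.

The set of $\Lambda_0\in G$ with $\mu(E)<2^{-7d^2L}$ has measure at most $2^{-d^2L}$. By Borel–Cantelli, for almost every $\Lambda_0\in G$ we have $\mu(E)\ge2^{-7d^2L}$ for all large $L$ and all $t,S\le L^2$.

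Choose $\mathcal S\subset g_tE$ maximal with the matrices $X(w)$ being $2^{-S}$-separated. Cover each plaque by $2^{ht+o(L)}$ balls of radius $c2^{-t}$, with $c$ small. By (2.1), $E$ meets each of them in a set covered by $O(\#\mathcal S)$ balls of radius $2^{-t-S}$. So (3.2) gives
$$2^{-7d^2L}\le\#\mathcal S\cdot2^{-hS+o(L)}.$$
The lower bound on $\delta$ holds because $E\subset G$ and $t+S\le KL$. ∎

We next explain how to pass from one orbit to another. Multiplying block matrices gives
$$\bar u_Yu_{-X}=u_*\,c(X,Y)\,\bar u_*,\qquad c(X,Y)=\operatorname{diag}\big((I-XY)^{-1},\,I-YX\big).\tag{3.3}$$
Hence, if $p=\bar u_Yz$ and $v$ are near $I$, there are $X$ and $p'=\bar u_{Y'}z'$ with $u_Xpv=p'$ and
$$|X|\ll|v-I|,\qquad|Y'|\ll|Y|+|v-I|,\qquad z'=z\,z_-(v)+O(|Y||v-I|).\tag{3.4}$$
If $\Lambda=v\Lambda'$, then $u_X$ turns $p\Lambda$ into $p'\Lambda'$. We call this a *switch* from $\Lambda$ to $\Lambda'$.

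Between switches, the flow keeps $z$ fixed and contracts $Y$. Switches $X_i$ made at times $s_i$ are realized by the single matrix $X=\sum2^{-s_i}X_i$. At time $s$, the resulting true orbit differs from the piecewise path by $u_{X'}$, where
$$X'=\sum_{s_i>s}2^{s-s_i}X_i .\tag{3.5}$$

**Proposition 3.2.** *There is an integer $K_0$ such that the following holds for all large integers $L$, with $r=2^{-L}$. Let $t$ be an integer with $0\le t\le20K_0L$, and let $p\in P^-$ satisfy $|p-I|\le r^{5/2}$. Then there are $X$ with $|X|\ll r$ and $p'\in P^-$ with $|p'-I|\le r^{11/4}$ such that*
$$g_{K_0L}u_Xp\Lambda_t=p'\Lambda_{t+K_0L},\qquad\delta(g_su_Xp\Lambda_t)\ge\kappa+\tfrac12r^{1/2}\quad(0\le s\le K_0L).$$

*Proof.* Let $\mathfrak z$ be the Lie algebra of $Z$, and let $D=\dim\mathfrak z$. Choose an integer $k\ge(D+2)/\sigma$, and put
$$\vartheta=\frac1{10(D+1)},\qquad\beta=\min\Big(\frac1{50k},\frac{\vartheta\gamma}{600}\Big),\qquad J=\Big\lceil\frac{200d^2}\beta\Big\rceil,\qquad K_0=kJ .$$
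Divide $[t,t+K_0L]$ into $k$ windows of length $S=JL$. In Steps 1–3 we work in one window, with the set $\mathcal S$ of Proposition 3.1(b). Time is measured from the start of the window.

**Step 1: a time at which past and future branch fully.** For $1\le j\le J$, partition $\mathcal S$ according to the dyadic cube of side $r^j$ that contains $X(w)$, and call this partition $\mathcal P_j$. Define $\mathcal Q_j$ in the same way using $Y(w')$. Let $\mathcal P_0$ and $\mathcal Q_0$ be trivial.

The atoms of $\mathcal P_J$ have $O(1)$ elements. So do those of $\mathcal Q_J$. Indeed, if two values $Y(w')$ differ by a small multiple of $2^{-S}$, flowing back shows that the values $X(w)$ differ by $O(r^32^{-S})$.

Put $a_j(\Lambda)=\#\mathcal P_j(\Lambda)/\#\mathcal P_{j+1}(\Lambda)$. Then $\sum_{j<J}\log a_j\ge(hJ-9d^2)L$. By Lemma 2.1, each atom splits into at most $2^{(h+\beta/40)L}$ atoms of the next partition. So all but a proportion $o(1)$ of the lattices satisfy $\log a_j\le(h+\beta/20)L$ for every $j$. For these lattices, at most $J/10$ indices have $\log a_j<(h-\beta)L$. The same holds for the partitions $\mathcal Q_j$.

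By averaging, there are $2\le j\le J-2$ and $\mathcal S_1\subset\mathcal S$ with $\#\mathcal S_1\ge\#\mathcal S/2$ such that, for $\Lambda\in\mathcal S_1$,
$$\#\mathcal P_{j+2}(\Lambda)\le r^{h-\beta}\#\mathcal P_{j+1}(\Lambda),\qquad\#\mathcal Q_{J-j+2}(\Lambda)\le r^{h-\beta}\#\mathcal Q_{J-j+1}(\Lambda).\tag{3.6}$$
Put $\tau=jL$, $\mathcal P=\mathcal P_{j+1}$ and $\mathcal Q=\mathcal Q_{J-j+1}$. At time $\tau$, two lattices in one atom of $\mathcal P$ differ by $\bar u_Yzu_X$, with $|X|\ll r$ and $|Y|,|z-I|\ll r^3$. The symmetric statement holds for $\mathcal Q$.

**Step 2: localization.** Let $\mathcal B_r$ consist of the $w$ such that $w^{\pm1}$ have off-diagonal blocks of norm at most $r$ and diagonal blocks within $r^2$ of the identity. Then $\mathcal B_r\mathcal B_r\subset\mathcal B_{Cr}$, and $\mathcal B_r$ has Haar measure $\asymp r^{2mn+2D}$. A maximal packing therefore partitions $\Omega$ into *boxes*, each contained in a set $\mathcal B_{Cr}\Lambda^\circ$, so that at time $\tau$ every atom of $\mathcal P$ or $\mathcal Q$ meets $O(1)$ boxes.

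Starting from $\mathcal S_1$, repeatedly delete the remaining part of any intersection of an atom with a box if it has fewer than $c$ times as many elements as the whole atom. For a small constant $c$, this does not exhaust $\mathcal S_1$. Let $\mathbb P$ be the uniform measure on the survivors in one box.

For a survivor write $g_\tau\Lambda=w_\Lambda\Lambda^\circ$. Define the bounded quantities
$$x_\Lambda=\frac{X(w_\Lambda)}r,\qquad y_\Lambda=\frac{Y(w_\Lambda)}r,\qquad\zeta^\pm_\Lambda=\frac{\ln z_\pm(w_\Lambda)}{r^2}\in\mathfrak z .$$
By (2.2), $x$ and $y$ take values in sets of the form $E^+$ and $E^-$. Left multiplication by $u_X$ changes neither $Y(w)$ nor $z_-(w)$. So $(y,\zeta^-)$ varies by $O(r)$ on each atom of $\mathcal P$. Likewise $(x,\zeta^+)$ varies by $O(r)$ on each atom of $\mathcal Q$.

By (2.1), the survivors in one atom of $\mathcal P$ with $x$ in a cube of side $r$ lie in $O(1)$ atoms of $\mathcal P_{j+2}$, and symmetrically for $y$. Thus (3.6) and the deletion rule give
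$$\mathbb P(\mathsf a\cap\{x\in I\})\ll r^{h-\beta}\,\mathbb P(\mathsf a),\qquad\mathbb P(\mathsf b\cap\{y\in I'\})\ll r^{h-\beta}\,\mathbb P(\mathsf b)\tag{3.7}$$
for all $\mathsf a\in\mathcal P$, $\mathsf b\in\mathcal Q$ and all cubes $I,I'$ of side $r$.

**Step 3: the displacement in one window.** Put $[x,y]=\operatorname{diag}(xy,-yx)\in\mathfrak z$. For survivors $\Lambda,\Lambda'$, define
$$\Phi(\Lambda,\Lambda')=\zeta^-_\Lambda-\zeta^+_{\Lambda'}+[x_{\Lambda'},y_\Lambda].$$
By (3.3),
$$z_-(w_\Lambda w_{\Lambda'}^{-1})=z_-(w_\Lambda)\,c\big(X(w_{\Lambda'}),Y(w_\Lambda)\big)\,z_+(w_{\Lambda'})^{-1}=\exp\big(r^2\Phi(\Lambda,\Lambda')+O(r^4)\big).\tag{3.8}$$
In particular $\Phi(\Lambda,\Lambda)=O(r^2)$. We need two facts about the law of $\Phi$ under $\mathbb P\times\mathbb P$.

*Fourier decay.* The brackets $[x,y]$ span $\mathfrak z$. So we may give $\xi\in\mathfrak z^*$ the norm $\lambda=|\xi|$ of the bilinear form $\xi([x,y])$. Let $r^{-\vartheta}\le\lambda\le r^{-1}$. By (3.7) and Lemma 2.1, the laws of $x$ and $y$ give a cube of side $1/\lambda$ mass
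$$O(\lambda^{-h}r^{-2\beta})\le\lambda^{-h+\gamma/200}.$$
Apply Lemma 3.3, taking for $\varphi^+$ and $\varphi^-$ the conditional expectations of $e^{-i\xi(\zeta^+)}$ given $x$ and of $e^{i\xi(\zeta^-)}$ given $y$. We obtain
$$\big|\mathbb E\,e^{i\xi(\Phi)}\big|\ll|\xi|^{-\sigma}\qquad(r^{-\vartheta}\le|\xi|\le r^{-1}).\tag{3.9}$$

*A symmetric minorant.* Group the survivors into *cells* according to the dyadic cubes of side $r$ that contain $x$ and $y$. By Lemma 2.1 there are at most $r^{-2h-2\beta}$ cells. So the cells $\mathsf c$ with $\mathbb P(\mathsf c)\ge r^{2h+3\beta}$ have total mass at least $1/2$. Summing over these cells only, define
$$\mathbb P'=\sum_{\mathsf c}\mathbb P(\mathsf c)\ \mathbb P(\cdot\,|\mathsf c)\times\mathbb P(\cdot\,|\mathsf c).$$
On the support of $\mathbb P'$ we have
$$\Phi(\Lambda,\Lambda')=\zeta^+_\Lambda-\zeta^+_{\Lambda'}+O(r).\tag{3.10}$$
Only $O(1)$ cells meet both a given $\mathsf a\in\mathcal P$ and a given $\mathsf b\in\mathcal Q$. Hence (3.7) yields
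$$\mathbb P'(\mathsf a\times\mathsf b)\ll r^{-5\beta}\,\mathbb P(\mathsf a)\,\mathbb P(\mathsf b).\tag{3.11}$$
Note also that $\Phi$ varies by $O(r)$ on $\mathsf a\times\mathsf b$.

**Step 4: the sum over the windows.** Let $\Psi=\Phi_1+\dots+\Phi_k$ be the sum of independent displacements from the $k$ windows, and put $\rho=r^{4/5}$.

First use the measures $\mathbb P'$. Given the cells, (3.10) shows that $\Psi$ is, up to $O(r)$, the difference of two independent, identically distributed, bounded vectors. By Cauchy–Schwarz, the event $|\Psi|\le\rho/4$ has measure $\gg\rho^D$. By (3.11), under the measures $\mathbb P\times\mathbb P$ we therefore have
$$\operatorname{Prob}(|\Psi|\le\rho/2)\gg r^{5k\beta}\rho^D\ge r^{1/10}\rho^D .$$

Take a smooth $\chi\ge0$ supported in the unit ball of $\mathfrak z$, with $\chi\ge1$ on the ball of radius $1/2$. Put
$$F(\zeta)=\rho^{-D}\,\mathbb E\,\chi\big((\zeta-\Psi)/\rho\big).$$
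Then $F(0)\gg r^{1/10}$. By Fourier inversion,
$$\sup|\nabla F|\ll\int|\xi|\,|\hat\chi(\rho\xi)|\prod_{i=1}^k\big|\mathbb E\,e^{i\xi(\Phi_i)}\big|\,d\xi\ll r^{-\vartheta(D+1)}=r^{-1/10}.$$
Here we used the trivial bound for $|\xi|\le r^{-\vartheta}$, then (3.9) up to $|\xi|=r^{-1}$, and the rapid decay of $\hat\chi$ beyond that. So $F>0$ on a ball of radius $\gg r^{1/5}$ about $0$.

Write $p=\bar u_Yz$. Since $|r^{-2}\ln z|\ll r^{1/2}$, we can choose a pair $(\Lambda,\Lambda')$ in each window so that
$$|\ln z+r^2\Psi|\le r^2\rho=r^{14/5}.$$

**Step 5: the orbit.** In each window we make three switches:

1. from the reference orbit to $\Lambda$, at time $0$;
2. from $g_\tau\Lambda$ to $g_\tau\Lambda'$, at time $\tau$;
3. from $g_S\Lambda'$ back to the reference orbit, at time $S$.

The first and third have size $O(r^3)$, and the second has size $O(r)$. By (3.4) and (3.8), the window adds $r^2\Phi(\Lambda,\Lambda')+O(r^3)$ to the logarithm of the $Z$-component. Since $S-\tau\ge2L$, the $Y$-component is $O(r^3)$ at the end of the window. After $k$ windows, $|p'-I|\ll r^{14/5}$.

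By (3.5), the true orbit stays within $O(r)$ of segments on which $\delta\ge\kappa+r^{1/2}$. This proves the proposition. ∎

### 3.3. The Cantor subset

The next lemma provides one level of the construction.

**Lemma 3.4.** *There are a neighbourhood $\mathcal O$ of $\Lambda_0$ and $\rho_0>0$ with the following property. For each $\eta>0$ there are an integer $T\ge1$ and $\varepsilon>0$ such that every $\Lambda\in\mathcal O$ has a set $\mathcal A(\Lambda)$ of $\lceil2^{(h-\eta)T}\rceil$ matrices satisfying:*

*(i) they have norm at most $\rho_0/2$ and are $3\rho_02^{-T}$-separated;*

*(ii) $g_Tu_X\Lambda\in\mathcal O$ for every $X\in\mathcal A(\Lambda)$;*

*(iii) if $X\in\mathcal A(\Lambda)$ and $|X'-X|\le\rho_02^{-T}$, then $\min_{0\le t\le T}\delta(g_tu_{X'}\Lambda)$ is at least $\kappa+\varepsilon$, and it is at most $\kappa+\eta$ when $d\ge3$.*

*Proof.* Fix a large $L_0$, and put
$$L_{j+1}=\lfloor1.1L_j\rfloor,\qquad r_j=2^{-L_j},\qquad t_j=K_0\sum_{i<j}L_i .$$
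Then $t_j\le20K_0L_j$ and $r_j^{11/4}\le r_{j+1}^{5/2}$. Choose $\mathcal O$ so small that one switch turns any $\Lambda\in\mathcal O$ into $p\Lambda_0$ with $|p-I|\le r_0^{5/2}$.

Let $\eta'$ be a small multiple of $\eta$, and let $T\in\mathcal T$ be large. Let $j$ be the first index with $L_j\ge\eta'T/(40K_0)$, and put $L=L_j$. Then $t_j\le\eta'T$ and $L\le\eta'T$. Put $T'=T-\lceil\eta'T\rceil$. The level has three parts.

*Correction.* Apply Proposition 3.2 with $L_0,\dots,L_{j-1}$ in turn. At time $t_j$ we reach $p\Lambda_{t_j}$ with $|p-I|\le2^{-5L/2}$.

*Branching.* Apply Proposition 3.1(b) with $t=t_j$ and $S=T'-t_j$. Switch to any $w\Lambda_{t_j}\in\mathcal S$, and switch back to the reference orbit at time $T'$. If $\eta'/\eta$ is small enough, there are at least $2^{(h-\eta)T}$ choices.

*Return.* Follow the reference orbit until time $T$. We arrive at $p'\Lambda_T$ with $|p'-I|\ll2^{-5L/2}$. This lattice lies in $\mathcal O$ for large $T$, which gives (ii).

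The resulting matrices have norm at most $Cr_0$, with $C$ independent of $L_0$, $\eta$ and $T$. Put $\rho_0=2Cr_0$. The matrix $X$ of the first branching switch solves $X(u_Xp)=X(w)$, and the second switch has size $O(2^{-3L})$. So different choices are $\gg2^{-T'}$ apart. This gives (i).

For (iii), use (3.5). On $[t_i,t_{i+1}]$ with $i<j$, we have $\delta\ge\kappa+r_i^{1/2}/2$ before the later switches are made. Those switches, and the change from $X$ to $X'$, move the orbit by $O(r_i)$. On $[t_j,T']$, the segment followed has $\delta\ge\kappa+2^{-L/2}$, and the perturbation is $O(2^{-L})$.

At a time $T-s\ge T'$, Proposition 3.1(a) gives
$$\delta(\Lambda_{T-s})-\kappa\ge\max\big(2^{-L/2},\,c_02^{-s/2}\big),$$
while the perturbation is $O(2^{-5L/2}+\rho_02^{-s})$. If $L_0$ was chosen so large that $\rho_0$ is much smaller than $c_0$, the lower bound in (iii) holds with $\varepsilon=2^{-L/2}/4$.

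Finally let $d\ge3$. By Proposition 3.1(c), we can fix $s$ so large that $\rho_02^{-s}$ is much smaller than $\eta$ and $\delta(\Lambda_{-s})<\kappa+\eta/2$. Since $\Lambda_{T-s}\to\Lambda_{-s}$ along $\mathcal T$, the upper bound holds at time $T-s$ for large $T$. ∎

For almost every $A$, the orbit $\{g_tu_A\mathbb Z^d:t\ge0\}$ is dense in $\mathcal X$, by ergodicity of the flow. So we can fix $A_0$ and $s_0$ with $g_{s_0}u_{A_0}\mathbb Z^d\in\mathcal O$.

Let $(\eta_i)$ be a sequence of positive numbers, and let $T_i,\varepsilon_i$ be given by Lemma 3.4. Put $s_i=s_0+T_1+\dots+T_i$. The ball of level $0$ is $B(A_0,\rho_02^{-s_0})$. Given a ball $B(A,\rho_02^{-s_{i-1}})$ of level $i-1$, its children are the closed balls
$$B\big(A+2^{-s_{i-1}}X,\ \rho_02^{-s_i}\big),\qquad X\in\mathcal A(g_{s_{i-1}}u_A\mathbb Z^d).$$
By (ii) the construction continues indefinitely. By (i) the children lie in their parent, and distinct balls of level $i$ are at least $\rho_02^{-s_i}$ apart.

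Let $\mathcal C$ be the intersection over $i$ of the unions of the balls of level $i$. By (iii), every $A\in\mathcal C$ satisfies
$$\min_{s_{i-1}\le t\le s_i}\delta(g_tu_A\mathbb Z^d)\ge\kappa+\varepsilon_i\qquad(i\ge1),\tag{3.12}$$
and this minimum is at most $\kappa+\eta_i$ when $d\ge3$.

### 3.4. Mass distribution and dimension of $\mathcal C$

Give mass $1$ to the ball of level $0$, and divide the mass of each ball equally among its children. Suppose that $\eta_i\to\eta\ge0$ and $T_{i+1}=o(s_i)$.

Let $\rho_02^{-s_{i+1}-1}\le s<\rho_02^{-s_i-1}$. A ball of radius $s$ meets at most one ball of level $i$. Its mass is therefore at most
$$\prod_{j\le i}2^{-(h-\eta_j)T_j}=s^{h-\eta-o(1)}.$$
The mass distribution principle [Fa] gives $\dim_H\mathcal C\ge h-\eta$.

First take $\eta_i=\eta$ for all $i$, with the same $T$ and $\varepsilon$ at each level. By (1.2) and (3.12), $\mathcal L\ge\kappa+\varepsilon$ on $\mathcal C$. So $f(\kappa+\varepsilon)\ge h-\eta$. Since $\eta$ is arbitrary, $\lim_{\kappa'\downarrow\kappa}f(\kappa')\ge h$.

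Next let $d\ge3$, and let $\eta_i\to0$. Repeat each value so often that $T_{i+1}=o(s_i)$. Then (3.12) and the accompanying upper bound give $\mathcal C\subset\Sigma(\kappa)$, while $\dim_H\mathcal C\ge h$. This proves Theorem 1.4. ∎

### 3.5. Proofs of Theorems 1.1–1.3

Write $f(\kappa-)$ and $f(\kappa+)$ for the one-sided limits of $f$. By monotonicity and Proposition 1.1(i),
$$f(\kappa+)\le f(\kappa)\le f(\kappa-)\le h(\kappa).\tag{3.13}$$
If $h(\kappa)=0$, all these numbers vanish, and so does $\dim_H\Sigma(\kappa)$.

Suppose that $h(\kappa)>0$, and that $d=3$ or $f(\kappa)>mn-1$. In the second case (3.13) gives $h(\kappa)>mn-1$. So (T) holds in both cases, by Proposition 1.1(ii). Theorem 1.4 gives $f(\kappa+)\ge h(\kappa)$, and equality holds throughout (3.13). This proves Theorems 1.1 and 1.2.

For $d\ge3$, Theorem 1.4 also gives
$$h(\kappa)\le\dim_H\Sigma(\kappa)\le f(\kappa)=h(\kappa),$$
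which proves Theorem 1.3. ∎
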